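\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\sq}{\Q^{\times2}}
\newcommand{\smat}[1]{\left(\begin{smallmatrix}#1\end{smallmatrix}\right)}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\title{On Watkins's Conjecture and the Order of the $2$-Selmer Group}
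\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $E$ be an elliptic curve over $\Q$ with conductor $N_E$ and discriminant $\Delta$. Its modular degree $m_E$ is the least degree of a nonconstant morphism $X_0(N_E)\to E$ over $\Q$. We say $E$ is optimal if the resulting map $J_0(N_E)\to E$ has connected kernel. Each isogeny class contains one optimal curve, and its modular degree divides that of every curve in the class.

In \cite[Conjecture 4.1]{Wat}, Watkins predicts that $2^{\rank E(\Q)}$ divides $m_E$. Curves of odd modular degree are studied in \cite{CE,Yaz,KK}. The conjecture is known in several families with a rational point of order $2$, where descent bounds the rank by the number of bad primes \cite{EP,CP}. For prime conductor, positive rank and root number $+1$, Kazalicki and Slijep\v{c}evi\'c prove that $4\mid m_E$ \cite{KS}. Dummigan \cite{Dum} treats arbitrary rank for a restricted class of curves, but assumes a $2$-adic $R=\T$ theorem. We prove a stronger form of the conjecture unconditionally, with no restriction on the rank or on the reduction of $E$ at any prime.

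\begin{thm}\label{main}
Suppose that $E(\Q)[2]=0$ and that neither $\Delta$ nor $-\Delta$ is a square. Then the order of the $2$-Selmer group $\Sel_2(E/\Q)$ divides $m_E$. In particular $2^{\rank E(\Q)}$ divides $m_E$.
\end{thm}

\begin{cor}\label{cor}
Watkins's conjecture holds for $100\%$ of elliptic curves over $\Q$ ordered by height. It holds for every curve whose mod $4$ representation is surjective, and for every curve of prime conductor.
\end{cor}

The hypotheses of the theorem fail only on a thin set of Weierstrass coefficients, and they follow from surjectivity mod $4$. For prime conductor, a curve with rational $2$-torsion has rank $0$ (see \cite{SW}), and the other curves satisfy the hypotheses by Lemma~\ref{cubic}. This gives the corollary.

We do not prove the conjecture for the remaining curves. If $E(\Q)[2]\neq0$, the relevant maximal ideal is Eisenstein. If $\Delta$ is a square, the auxiliary primes of Section~\ref{raise} do not exist. If $-\Delta$ is a square, the proofs of Lemmas~\ref{proj} and~\ref{cheb} break down.

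\subsection{Congruences and the modular degree}
Taylor \cite{Tay} proves the lower bounds conjectured by Kedlaya and Medvedovsky \cite{KM} for dihedral mod $2$ eigenspaces of prime level, and explains how such bounds bear on the parity of $m_E$. The representation $E[2]$ in Theorem~\ref{main} is dihedral, and the theorem finds one factor of $2$ in $m_E$ for each independent Selmer class. The modular degree of an optimal curve divides the congruence number \cite{ARS}. So the newform of $E$ is congruent modulo $\#\Sel_2(E/\Q)$ to an integral cusp form orthogonal to it.

The link between $\Sel_2(E/\Q)$ and the adjoint representation is Dummigan's. He also shows that the Taylor--Wiles method does not apply to his deformation problem, and we prove no $R=\T$ theorem. Instead we add one prime $q$ to the level for each Selmer class, with Frobenius a transposition on $E[2]$ as in \cite{MR,LL}. Ramification at $q$ is measured by a Hecke operator $\nu$, and global reciprocity essentially makes $\nu$ divisible by $2$ in the cotangent space of the Hecke algebra. An argument with Koszul complexes multiplies these factors of $2$ together. It is a variant of Wiebe's lemma \cite{Wieb}, suggested by the congruence modules of \cite{IKM}.

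Some Selmer classes are lost to local conditions. We recover the missing factors from groups acting on modular curves, extending the use of Atkin--Lehner involutions in \cite{CE,DK}. When $E[2]$ is unramified at $2$, where multiplicity one can fail \cite{Wies}, we also need the ordinary filtration.

\subsection{Reduction}
From now on $E$ satisfies the hypotheses of Theorem~\ref{main}. Put $V=E[2]$ and $h_p=\dim H^0(\Q_p,V)$. The Galois group acts on $V$ through $S_3$, and $V$ is absolutely irreducible and projective over $\F_2[S_3]$. The quadratic subfield of $\Q(V)$ is $\Q(\sqrt\Delta)$. Cyclic isogenies from $E$ have odd degree, so $V$ is unchanged by isogenies and quadratic twists. We write $\chi$ for the $2$-adic cyclotomic character and $I_p$ for inertia at $p$.

Every odd prime $p\mid N_E$ has one of four types.
\begin{itemize}
\item[(M)] $E$ has multiplicative reduction.
\item[(T)] $E$ has additive reduction, and its twist by $p^*=(-1)^{(p-1)/2}p$ is semistable at $p$.
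\item[(A3)] $I_p$ acts on $T_2E$ through a finite group of order divisible by $3$. Then $h_p=0$.
\item[(A4)] $I_p$ acts on $T_2E$ through a group of order $4$. Then $V$ is ramified at $p$ and $h_p=1$.
\end{itemize}

\begin{lem}\label{cubic}
If an elliptic curve over $\Q$ has no rational $2$-torsion and its discriminant is $\pm1$ or $\pm2$ times a square, then it has a prime of type \textup{(A3)}.
\end{lem}
\begin{proof}
Otherwise its $2$-division field is a cyclic cubic extension of $\Q$, $\Q(i)$ or $\Q(\sqrt{\pm2})$ unramified at odd primes. It is also unramified above $2$, since the residue field there is $\F_2$. But these four fields have class number one.
\end{proof}

Twist $E$ by the product of the $p^*$ over the primes of type (T), and let $E_0$ be the optimal curve in the resulting class. This twist is unramified at $2$. Write $N$ for the conductor of $E_0$, $m$ for its modular degree, and $T=T_2E_0$. Types will always refer to $E$. We prove the following in Section~\ref{twist}.

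\begin{prop}\label{twistprop}
We have $\ord_2m_E\geq\ord_2m+\sum_{p\text{ of type \textup{(T)}}}(1+h_p)$.
\end{prop}

Let $\m$ be the ideal generated by $2$ and the $T_\ell-a_\ell(E_0)$, for $\ell$ prime to $2N$ and to the level. For a modular curve $X$, let $H(X)$ be the $2$-adic Tate module of its Jacobian, localized at $\m$. Let $\T$ be the $\Z_2$-algebra generated by the $T_\ell$ acting on it. By \cite[Theorem 3]{Car} there is a representation $\rho:G_\Q\to\GL_2(\T)$ with determinant $\chi$ and $\tr\rho(\Frob_\ell)=T_\ell$. The map $\T[G_\Q]\to M_2(\T)$ is onto, and it makes $H(X)$ an $M_2(\T)$-module. So every simple Galois subquotient of $H(X)$ is isomorphic to $V$.

Put $H=H(X_0(N))$. The parametrization of $E_0$ gives $\phi^*:T\to H$ and $\phi_*:H\to T$ with $\phi_*\phi^*=m$. We will bound this composite by the next proposition.

\begin{prop}\label{koszul}
Let $A$ be a commutative ring and $\p$ an ideal. Let $C$ be a complex of $A$-modules in degrees $\geq0$ with no higher homology, and let $v\in H_0(C)$ be killed by $\p$. Let $Z$ be an $A/\p$-module, and $\xi:C_g\to Z$ a linear map vanishing on $dC_{g+1}$. For $x_1,\dots,x_g\in\p$, choose a chain map $\psi$ from the Koszul complex $K(x_1,\dots,x_g)$ to $C$ such that $\psi(1)$ represents $v$, and put
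\[\theta(x_1,\dots,x_g)=\xi\psi(\epsilon_1\wedge\dots\wedge\epsilon_g).\]
\begin{enumerate}
\item $\theta$ is independent of $\psi$ and defines a linear map $\bigwedge^g(\p/\p^2)\to Z$.
\item Let $C'$ be another complex in degrees $\geq 0$ with no higher homology. Suppose that multiplication by $\kappa\in\p$ on $C$ is a composite of chain maps $C\xrightarrow{\alpha}C'\xrightarrow{\beta}C$, where $\alpha(v)=0$ in $H_0(C')$ and $\xi\beta(C'_g)\subseteq2Z$. Then $\theta(\kappa,x_2,\dots,x_g)\in2Z$.
\end{enumerate}
\end{prop}
\begin{proof}
The Koszul complex is free and $C$ is a resolution, so $\psi$ exists and is unique up to a homotopy $h$. We have $\xi dh=0$ by assumption, and $\xi hd=0$ because the Koszul differential has entries in $\p$. So $\theta$ is well defined. If $x_i=\sum_j a_{ij}y_j$ with $y_j\in\p$, we may take $\psi$ to factor through the map $\bigwedge(a_{ij}):K(x)\to K(y)$. Hence $\theta$ is $A$-multilinear and alternating. It kills $\p^2$ because $\p$ kills $Z$.

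For the second part, choose $\psi':K(x_2,\dots,x_g)\to C$ lifting $v$. Then $\alpha\psi'$ is zero on $H_0$, so $\alpha\psi'=dh+hd$ for some $h$. The formulas $\psi(w)=\psi'(w)$ and $\psi(\epsilon_1\wedge w)=\beta h(w)$ define a chain map on $K(\kappa,x_2,\dots,x_g)$. Its top component lands in $\beta(C'_g)$.
\end{proof}

Two cases at $2$ need names. We are in the \emph{ordinary case} if $4\nmid N$ and $E_0$ is not supersingular at $2$. We are in the \emph{unramified case} if $4\nmid N$ and $V$ is unramified at $2$; this implies the ordinary case.

In the ordinary case, every eigenform congruent to $E_0$ of level not divisible by $4$ is ordinary at $2$. On $I_2$ its representation is an extension of $1$ by $\chi$ (for odd level see \cite[Theorems 2.5, 2.6]{Edi}). For $M=H(X)$ of such a level, let $M^\mu$ be the submodule on which $I_2$ acts by $\chi$, and put $M^\et=M/M^\mu$. Then $M^\mu$ is the localized Tate module of the multiplicative part of the N\'eron model at $2$. The Weil pairing makes $M^\mu$ and $M^\et$ dual.

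\section{Raising the level}\label{raise}
Call a prime $q\nmid6N$ \emph{admissible} if $\Frob_q$ has order $2$ on $V$. Let $N'$ be the product of $N$ and some distinct admissible primes, and let $q$ be another admissible prime. Put $H'=H(X_0(N'))$ and $M=H(X_0(N'q))$. The degeneracy maps give $\iota:H'^2\to M$ and $\pi:M\to H'^2$, with
\begin{equation}\label{gram}
\pi\iota=\begin{pmatrix}q+1&T_q\\T_q&q+1\end{pmatrix}.
\end{equation}
Put $\eta=\iota\pi$. Let $F$ be a lift of Frobenius at $q$, and $\tau$ a generator of tame inertia. Since $F$ is not scalar on $V$, there is a basis in which $\rho(F)=\smat{0&-q\\1&t}$. The matrix $\rho(\tau)-1$ has trace zero and square zero, so conjugation by $\rho(F)$ multiplies it by $q$. Comparing entries, we find
\begin{equation}\label{nu}
\rho(\tau)-1=\begin{pmatrix}x&-\nu\\ \nu&-x\end{pmatrix},\qquad(1+q)x=-t\nu,
\end{equation}
for some $x,\nu\in\T$.

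\begin{thm}\label{periodic}
The sequence
\[\cdots\xrightarrow{\ \eta\ }M\xrightarrow{\ \nu\ }M\xrightarrow{\ \eta\ }M\xrightarrow{\ \nu\ }M\xrightarrow{\ \pi\ }H'^2\longrightarrow0\]
is exact. In the ordinary case it remains exact with $M^\et$ and $H'^\et$ in place of $M$ and $H'$.
\end{thm}
\begin{proof}
By Ihara's lemma, the kernel of $J_0(N')^2\to J_0(N'q)$ is isomorphic to the Shimura subgroup \cite[Theorem 4.3]{Rib84}. Its Galois action is abelian. So $\iota$ is injective with torsion-free cokernel, and dually $\pi$ is onto.

On a $q$-old eigenform we have $x=\nu=0$. On a $q$-new eigenform, $F$ has eigenvalues $-w$ and $-qw$, where $w$ is the Atkin--Lehner involution at $q$. There \eqref{nu} gives $x=w\nu$, and $\nu\neq0$ because the monodromy is nonzero. Therefore $\ker\nu$ is the saturated old submodule, which is $\iota(H'^2)=\eta M$. Also $\ker\eta=\ker\pi$ is the saturated new submodule $M^{\rm new}$.

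It remains to show that $\nu M=M^{\rm new}$. This is a form of Mazur's principle. Since $x=w\nu$ on $M$, we have $(\tau-1)M\subseteq\nu M\subseteq M^{\rm new}$. By Grothendieck's description of monodromy, $\tau-1$ maps $M$ into its toric part at $q$, with cokernel the localized component group. Each $T_\ell$ acts on the component group of $J_0(N'q)$ at $q$ by $\ell+1$ \cite[Theorem 3.12]{Rib90}, so this cokernel vanishes.

Thus $M^{\rm new}/(\tau-1)M$ is torsion-free, and $F$ acts on it as $-w$. So $M^{\rm new}/\nu M$ is an $M_2(\T)$-module on which $\rho(F)$ commutes with all matrices. The commutator of $\rho(F)$ with $\smat{1&0\\0&0}$ is invertible, so this module is zero.

In the ordinary case we need one more fact.

\begin{lem}
The map $\pi:M^\mu\to(H'^\mu)^2$ is onto.
\end{lem}
\begin{proof}
The N\'eron cotangent space of $J_0(N')$ over $\Z_2$ is the module of regular differentials on the semistable model of $X_0(N')$ \cite[Section 2]{Maz}. It consists of the forms $a$ with integral expansion at $\infty$; when $N'$ is even we also require this of $a|w_2$. The same holds at level $N'q$.

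Suppose that the pullback of $(a,b)$ to level $N'q$ is divisible by $2$. Applying $w$ as well, we see that both $a(z)+qb(qz)$ and $b(z)+qa(qz)$ have even expansions. Looking at the first odd coefficient shows that $a$ and $b$ have even expansions. The same argument applies after $w_2$. Hence the pullback on cotangent spaces is injective mod $2$, and $\pi$ is onto on the Lie algebras of the special fibers.

The Lie algebra of the multiplicative part is the functorial summand on which the $2$-power operation is bijective. So $\pi$ is onto there too, and Nakayama's lemma finishes the proof.
\end{proof}

By the snake lemma, the kernel of $\pi$ on $M^\et$ is the image of $M^{\rm new}$, which is $\nu M^\et$. By duality, $\iota:(H'^\et)^2\to M^\et$ is injective with torsion-free cokernel. So the kernel of $\nu$ on $M^\et$ is $\eta M^\et$, and the kernel of $\eta$ is that of $\pi$.
\end{proof}

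Now fix distinct admissible primes $q_1,\dots,q_g$, and from here on put $M=H(X_0(Nq_1\cdots q_g))$. We get commuting operators $\nu_i$ and $\eta_i$ on $M$, which commute with $M_2(\T)$. Let $C$ be the total complex with one copy $M[a]$ of $M$ for each $a\in\Z_{\geq0}^g$, in degree $\sum a_i$. Up to the usual sign, the map lowering $a_i$ by one is $\nu_i$ if $a_i$ is odd and $\eta_i$ if $a_i$ is even.

Applying Theorem~\ref{periodic} one prime at a time shows that $C$ is a resolution of $H^{2^g}$. In the ordinary case, $C^\et$ is a resolution of $(H^\et)^{2^g}$. The terms with all $a_i\leq1$ form the subcomplex $K(\nu_1,\dots,\nu_g)\otimes M$.

Let $\lambda:\T\to\Z_2$ be the eigensystem of $E_0$, so that $\lambda(\nu_i)=0$. Define $\xi:M\to T$ by mapping to $H^{2^g}$, applying $(1,-1)$ in each of the $g$ directions, and then applying $\phi_*$. This map is $M_2(\T)$-linear through $\lambda$, and \eqref{gram} gives
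\begin{equation}\label{xieta}
\xi\eta_i=(q_i+1-a_{q_i}(E_0))\,\xi.
\end{equation}

\section{The primes dividing $N$}\label{bad}
For each $p\mid N$ we choose compact open subgroups $K_p\lhd K_p^+$ of $\PGL_2(\Q_p)$, with quotient $W_p$. Write $p^e\,\|\,N$.
\begin{itemize}
\item Let $p$ have type (A4), so that $e=2$. Take $K_p^+$ to be the conjugate of $\PGL_2(\Z_p)$ in which $K_0(p^2)$ is the preimage of the diagonal torus $D_p\subset\PGL_2(\F_p)$. Take $K_p$ so that $W_p=\PGL_2(\F_p)$.
\item Let $p$ be any other odd prime, or let $p=2$ and $e=1$. Take $K_p=K_0(p^e)$, and obtain $K_p^+$ by adjoining the Atkin--Lehner element.
\item Let $p=2$ and $e\geq2$. Take $K_2=K_0(2^e)$, which is the fixer of a path of length $e$ in the Bruhat--Tits tree. Take $K_2^+$ to be the stabilizer of the path obtained by deleting the two endpoints. Then $W_2=S_3$ if $e=2$, and $W_2$ is dihedral of order $8$ if $e\geq3$.
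\end{itemize}
If $\Delta<0$ we make one change. Since $-\Delta$ is not a square, we may choose a prime $p_0\mid N$ with $\ord_{p_0}\Delta$ odd. We replace $K^+_{p_0}$ by its subgroup of elements whose determinant has even valuation. This has no effect if $p_0$ has type (A4), or if $p_0=2$ and $e=2$.

Put $W=\prod W_p$ and $D=\prod D_p$. Let $K$ be the product of the $K_p$, with maximal level at the other primes. Let $\Pi$ be the automorphic representation of $E_0$, and put $\sigma_p=\Pi_p^{K_p}$ and $\sigma=\bigotimes\sigma_p$. This is an absolutely irreducible representation of $W$ with rational character. Indeed $\sigma_p$ is the line of newvectors unless $p$ has type (A4). In that case it is a principal series of dimension $p+1$ if $p\equiv1\bmod4$, and cuspidal of dimension $p-1$ if $p\equiv3\bmod4$.

Set $\gamma_p=\ord_2(\#W_p/\dim\sigma_p)$ and $\gamma=\sum\gamma_p$. Then:
\begin{equation}\label{gains}
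\begin{array}{l|c|c|c|c}
&\text{(A4)}&\text{other odd }p\mid N,\text{ or }p=2\,\|\,N&p=2,\ 4\,\|\,N&p=2,\ 8\mid N\\ \hline
\gamma_p\text{ if }p\neq p_0&\geq2&1&1&3\\
\gamma_p\text{ if }p=p_0&\geq2&\geq0&1&\geq2
\end{array}
\end{equation}

For a product $R$ of distinct admissible primes, let $X_R$ be the modular curve of level $K\cap K_0(R)$. It may be geometrically disconnected. The group $W$ acts on it, and $X_R/D=X_0(NR)$. Put $P=H(X_R)$. The kernel of pullback from $J_0(NR)$ has abelian Galois action, so $H(X_0(NR))=P^D$. Let $e_\sigma\in\Q[W]$ be the central idempotent of $\sigma$. For $Y=P^D$, or its quotient $Y=(P^D)^\et$, write $Y^\sigma=Y\cap e_\sigma(Y\otimes\Q)$.

\begin{thm}\label{sigma}
The complex $C^\sigma$ is a resolution of $(H^\sigma)^{2^g}$. We have $\phi^*T\subseteq H^\sigma$ and $\xi(M^\sigma)\subseteq2^\gamma T$. In the unramified case, $(C^\et)^\sigma$ is a resolution of $((H^\et)^\sigma)^{2^g}$, and $M^\sigma\to(M^\et)^\sigma$ is onto.
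\end{thm}
\begin{proof}
We begin with a freeness statement.

\begin{lem}\label{proj}
The module $P$ is projective over $\Z_2[W]$. In the unramified case, so are $P^\mu$ and $P^\et$.
\end{lem}
\begin{proof}
When $4\nmid N$, the group $W$ acts on the semistable model of $X_R$ over $\Z_2$ given by \cite[VI.6]{DR}. Suppose that an involution in $W$ fixes a noncuspidal geometric point, either in characteristic $0$ or on this special fiber. It is then induced by a self-quasi-isogeny $u$ of the underlying elliptic curve, of finite order modulo $\Q^\times$. Replacing $u$ by an odd power, we may assume this order is a power of $2$.

Up to $\Q^\times$, we then have $u=1\pm i$ or $u=\sqrt{-d}$. Here $d>0$ is the squarefree part of $\deg u$. It divides $N$, and it is prime to $p_0$ if $\Delta<0$. So $\Q(u)$ belongs to a finite list of imaginary quadratic fields, none of which is $\Q(\sqrt\Delta)$.

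For each field in the list, choose a prime $\ell\nmid2NR$ that is inert in it and whose Frobenius has order $3$ on $V$. Let $L$ be the product of these primes. The operator $T_L$ is invertible on $P$ and factors through the curve $X$ obtained by adding $K_0(L)$ to the level. So $P$ is a summand of $H(X)$, compatibly with $W$ and $G_\Q$, and it suffices to treat $H(X)$.

No $u$ as above preserves a subgroup of order $\ell$ when $\ell$ is inert in $\Q(u)$. Hence a Sylow $2$-subgroup $W'$ of $W$ acts freely on the complement $X^\circ$ of the cusps, in both characteristics. It follows that $R\Gamma_c(X^\circ_k,\F_2)$ is a perfect complex of $\F_2[W']$-modules for $k=\overline\Q$, and also for $k=\overline\F_2$ when $4\nmid N$. Its $H^0$ vanishes.

Let $k=\overline\Q$. Choose a prime $\ell$ congruent to $1$ modulo the level with Frobenius of order $3$ on $V$; this is possible because $A_3$ is the commutator subgroup of $S_3$. Then $T_\ell-\ell-1$ is not in $\m$, and it kills $H^2_c$ and the contribution of the cusps. The localization of the complex at $\m$ is therefore a perfect complex with the single cohomology group $H(X)/2$. This group is thus free over $\F_2[W']$, and $H(X)$ is projective over $\Z_2[W]$.

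Let $k=\overline\F_2$. Now $H^2_c$ vanishes by Artin--Schreier theory, so $H^1_c(X^\circ_k,\Z_2)$ is free over $\Z_2[W']$. This module is the preimage of $H^1(X_k,\Z_2)$ in $H^1_c(X^\circ_{\overline\Q},\Z_2)$. Moreover $H^1(X_k,\Z_2)(1)$ is the Tate module of the multiplicative part of the N\'eron model. So the preimage is Hecke stable, and its localization is $H(X)^\mu$ up to a Tate twist. Thus $H(X)^\mu$ is projective, and so is its dual $H(X)^\et$.
\end{proof}

In the unramified case the lemma gives $(P^D)^\et=(P^\et)^D$, and the following argument applies to $P^\et$ as well as to $P$.

For $p$ of type (A4), let $U_p\subset W_p$ be the upper unipotent subgroup, with averaging idempotent $e_p$. Let $\Gamma_p$ be the module induced from the Borel subgroup acting on $\Z_2$-valued functions on $\F_p$ of sum zero. After adjoining a $p$th root of unity it is induced from a nontrivial character of $U_p$. So it is the Gelfand--Graev module: it is projective, and it contains $\sigma_p$ once. For the other $p$, put $\Gamma_p=\Z_2[W_p]$. Let $\Gamma=\bigotimes\Gamma_p$ and $B=\End_W(\Gamma)$. Then
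\[P^\flat:=\Hom_W(\Gamma,P)=\prod_{p\text{ of type (A4)}}(1-e_p)\,P^D\]
is a functorial summand of $P^D$. It contains $(P^D)^\sigma$, because $\sigma^D$ is a line and $\sigma$ occurs in $\Gamma$.

We claim that $P^\flat$ is projective over $B$. If $p$ has type (A4), the coinvariants of $P$ under $W_p$ are torsion-free by Lemma~\ref{proj}. They vanish rationally, since $V$ is ramified at $p$, so they are zero. A simple $\overline\F_2[W_p]$-module with trivial action of $U_p$ is trivial, and every other simple module is a quotient of $\Gamma_p\otimes\overline\F_2$. Hence every simple quotient of $P$ is a quotient of $\Gamma$. Being projective, $P$ is a summand of some $\Gamma^n$, and the claim follows.

Since $\sigma$ occurs once in $\Gamma$, we have $e_\sigma(B\otimes\Q)=\Q_2e_\sigma$. Let $b=\beta e_\sigma$ generate $B\cap\Q_2e_\sigma$. By projectivity, $(P^D)^\sigma=P^\flat b$. The trace of an endomorphism of a projective $\Z_2[W]$-module is divisible by $\#W$. The trace of $b$ on $\Gamma$ is $\beta\dim\sigma$, so $2^\gamma\mid\beta$.

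The $\flat$ part of the augmented complex $C\to H^{2^g}$ is an exact complex of projective $B$-modules, bounded on the right. It is therefore split, and it remains exact after applying $b$. The map $\xi$ factors through the $\Pi$-isotypic quotient, so $\xi(yb)=\beta\xi(y)$ for $y\in M^\flat$. The submodule $\phi^*T$ is $\Pi$-isotypic, so it lies in $H^\sigma$. Finally $M^\flat\to(M^\et)^\flat$ is onto, and it remains onto after applying $b$.
\end{proof}

\section{Local conditions}\label{local}
Let $A$ be the image of $\T$ in $\End(M^\sigma)$, and let $\p$ be the kernel of $\lambda:A\to\Z_2$. We now regard $\rho$ as valued in $\GL_2(A)$. Choose a basis $e_1,e_2$ of $T$, with $e_1$ spanning the line where $I_2$ acts by $\chi$ in the ordinary case. Normalize $\rho$ so that $\lambda\circ\rho$ is the representation $\rho_T$ in this basis. Fix $\tau_0\in I_2$ with $\chi(\tau_0)=-1$. Define $\kappa\in\p$ to be the lower left entry of $\rho(\tau_0)$ in the unramified case, and $0$ otherwise.

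Fix $k\geq1$ such that $2^{k+1}\nmid p^2-1$ for all odd $p\mid N$. A homomorphism $\partial:\p/\p^2\to\Z/2^{k+1}$ is the same as a derivation of $A$ along $\lambda$. It gives a cocycle $\partial\rho\cdot\rho_T^{-1}$ with values in trace zero matrices. Reduce this cocycle mod $2$ and apply the $\GL_2(\F_2)$-equivariant map
\[\smat{x&y\\z&x}\longmapsto ye_1+ze_2.\]
We obtain a class $c_\partial\in H^1(\Q,V)$.

Let $\mathcal K_p\subseteq H^1(\Q_p,V)$ be the Kummer image of $E(\Q_p)$ for the original curve $E$. It is isotropic for the Tate pairing. For finite $p$ it has dimension $h_p$ if $p$ is odd, and $h_2+1$ if $p=2$.

\begin{thm}\label{localthm}
For each place $p$ there is a subspace $\mathcal L_p\subseteq\mathcal K_p$, independent of the $q_i$, with the following properties. If $p$ is not one of the $q_i$ and $\partial\kappa$ is even, then $c_\partial$ is orthogonal to $\mathcal L_p$. The codimension of $\mathcal L_p$ in $\mathcal K_p$ is at most $d_p$, where
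\[d_p=\begin{cases}
0&\text{if $E$ has good reduction at $p$, or $p$ has type \textup{(A3)},}\\
0&\text{if $E$ is multiplicative at $p$ and $\ord_p\Delta$ is odd,}\\
1&\text{if $E$ is multiplicative at $p$ and $\ord_p\Delta$ is even,}\\
1&\text{if $p$ has type \textup{(A4)}, or $p=2$ and $4\,\|\,N$,}\\
h_p&\text{if $p$ has type \textup{(T)},}\\
h_2+1&\text{if $p=2$ and $8\mid N$,}
\end{cases}\]
and $d_\infty$ is $1$ if $\Delta>0$ and $0$ if $\Delta<0$.
\end{thm}

At infinity, at the odd additive primes, and at $2$ when $8\mid N$, we take $\mathcal L_p=0$. At an odd good prime we take $\mathcal L_p=\mathcal K_p$, the group of unramified classes. The remaining cases occupy the rest of this section.

\subsection{$E$ is multiplicative at $p$, or ordinary at $p=2$}
The identity component of the N\'eron model contains $\mu_2$, which gives a line $V_1\subset V$. Let $\mathcal U_p$ be the image of the unit classes under $H^1(\Q_p,\mu_2)\to H^1(\Q_p,V)$. These classes come from flat cohomology over $\Z_p$, so $\mathcal U_p\subseteq\mathcal K_p$ by Lang's theorem.

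The kernel of $H^1(\Q_p,\mu_2)\to H^1(\Q_p,V)$ is generated by $\Delta$. Also $h_p=2$ if $\Delta$ is a local square, and $h_p=1$ otherwise. So $\mathcal U_p$ has codimension $1$ in $\mathcal K_p$ if $\ord_p\Delta$ is even, and codimension $0$ if it is odd.

\begin{lem}\label{unr}
If $\partial\kappa$ is even, the image of $c_\partial$ in $H^1(\Q_p,V/V_1)$ is unramified.
\end{lem}
\begin{proof}
Work in a basis of $T$ adapted to the local filtration. The image in question is the reduction of the lower left entry $z$ of the cocycle. For odd $p$, this entry is a cocycle with values in $\Z/2^{k+1}(-1)$. Its restriction to inertia is killed by $p^2-1$, so it is even by the choice of $k$.

Let $p=2$ and $\tau\in I_2$, and write $\rho_T(\tau)=\smat{\chi(\tau)&y(\tau)\\0&1}$. The identity $(\rho(\tau_0)+1)(\rho(\tau)-1)=0$ holds on every eigenform, and hence over $A$. Differentiating its bottom row gives
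\[(\chi(\tau)-1)\,\partial\rho_{21}(\tau_0)+2\,\partial\rho_{21}(\tau)=0,\qquad y(\tau)\,\partial\rho_{21}(\tau_0)+2\,\partial\rho_{22}(\tau)=0\]
in $\Z/2^{k+1}$. If $V$ is ramified at $2$, some $y(\tau)$ is odd, and the second equation shows that $\partial\rho_{21}(\tau_0)$ is even. If $V$ is unramified, this is our hypothesis on $\kappa$. The first equation now shows that $z(\tau)=\chi(\tau)^{-1}\partial\rho_{21}(\tau)$ is even.
\end{proof}

Units pair trivially with unramified characters, so $c_\partial$ is orthogonal to $\mathcal U_p$. At a multiplicative prime, including $2$, we take $\mathcal L_p=\mathcal U_p$.

\subsection{$p=2$ and $N$ is odd}
We use Fontaine's bound \cite[Th\'eor\`eme A]{Fon}. It says that over a $2$-adic field of ramification index $e$, the upper ramification group $G^u$ acts trivially on a finite flat group scheme killed by $2$ whenever $u>2e-1$.

The representation $A^2$ embeds in a power of the Tate module of an abelian variety with good reduction. So $\rho\bmod2$ is finite flat, and $c_\partial$ vanishes on $G^u$ for $u>1$. Kummer classes have the same property, since they define finite flat extensions of $\Z/2$ by $E[2]$. We will show that $c_\partial\in\mathcal K_2$, so that we may take $\mathcal L_2=\mathcal K_2$.

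Suppose that $E$ is ordinary. Consider the classes that vanish on these $G^u$ and have unramified image in $H^1(\Q_2,V/V_1)$. They include $\mathcal K_2$, and they include $c_\partial$ by Lemma~\ref{unr}. Those with trivial image lie in $\mathcal U_2$, because adjoining the square root of an element of odd valuation gives ramification break $2$. So this space has dimension at most $\dim\mathcal U_2+1=\dim\mathcal K_2$, and it equals $\mathcal K_2$.

Suppose that $E$ is supersingular. Then $L=\Q_2(V)$ is a tame $S_3$-extension with $e=3$, and $H^1(\Q_2,V)=\Hom_{S_3}(L^\times,V)$. A class vanishing on $G^u$ for $u>1$ kills the unit group $U_L^{(4)}$. The group $L^\times/L^{\times2}U_L^{(4)}$ has graded pieces $\Z/2$, $U_L^{(1)}/U_L^{(2)}$ and $U_L^{(3)}/U_L^{(4)}$. Inertia acts trivially on the first and last, so $V$ occurs at most once. These classes therefore span at most a line, and that line is $\mathcal K_2$.

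\subsection{$p=2$ and $4\,\|\,N$}
Here $\sigma_2$ is the sign character, which is the cuspidal representation of $\GL_2(\F_2)$. Every eigenform contributing to $M^\sigma$ is therefore supercuspidal of depth zero at $2$, with inertia acting on its Weil--Deligne representation through a group of order $3$. The associated abelian varieties have good reduction over $\Q_2(2^{1/3})$. Fontaine's bound over that field shows that $c_\partial$ vanishes on $G^u$ for $u>5/3$.

Take $\mathcal L_2$ to be the unramified classes $H^1(\F_2,V^{I_2})$, a space of dimension $h_2$. The curve $E$ has Kodaira type IV or IV$^*$, so its component group has odd order and $\mathcal L_2\subseteq\mathcal K_2$.

Let $L/\Q_2$ be an unramified extension over which $V^{I_2}$ is trivial. Then $\mathcal L_2$ is spanned by the corestrictions of the classes $\psi\otimes y$, where $y\in V^{I_2}$ and $\psi$ is the unramified quadratic character of $L$. Such a class pairs with $c_\partial$ to give $\psi\cup\langle y,c_\partial\rangle$. The quadratic character $\langle y,c_\partial\rangle$ vanishes on $G^2$, so it is cut out by the square root of a unit, and the cup product is zero. This completes the proof of Theorem~\ref{localthm}.

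\section{The divisibility}
Let $S$ be the group of classes in $\Sel_2(E/\Q)$ that lie in $\mathcal L_p$ at every place. Put $\varepsilon=1$ if $\Delta\in-2\sq$, and $\varepsilon=0$ otherwise.

\subsection{The bound for $E_0$}
\begin{thm}\label{bound}
We have $\ord_2m\geq\gamma+\dim S-\varepsilon$.
\end{thm}
\begin{proof}
We first choose the auxiliary primes.

\begin{lem}\label{cheb}
There is a subspace $S'\subseteq S$ of codimension at most $\varepsilon$ with the following property. Put $g=\dim S'$. For every $n$ there are admissible primes $q_1,\dots,q_g\nmid N_E$ with $a_{q_i}(E_0)\equiv q_i+1\bmod2^n$, such that evaluation at Frobenius gives an isomorphism
\[S'\longrightarrow\bigoplus_iV/(\Frob_{q_i}-1)V.\]
\end{lem}
\begin{proof}
Call $s\in G_\Q$ a transposition if it has order $2$ on $V$. Call it \emph{good} if moreover $\tr s=1+\det s$ on $T$. By Chebotarev's theorem and induction, it suffices to find, for each nonzero $\delta\in S'$, a good $s$ with $\delta(s)\notin(s-1)V$.

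Let $\mathcal G$ be the image of $G_\Q$ in $\GL(T)$. If $\delta$ does not come from $H^1(\mathcal G,V)$, it maps the kernel of $G_\Q\to\mathcal G$ onto $V$. We can then adjust any good element by an element of this kernel. So we need only show that good elements exist, and deal with $H^1(\mathcal G,V)$.

Choose $\omega\in\mathcal G$ of order $3$, and put $\mathcal O=\Z_2[\omega]$. Then $\End(T)=\mathcal O\oplus\mathcal Oj$, where $j$ is a conjugate-linear involution. Write $z(s)$ for the coefficient of $j$ in $s$. It is a unit exactly when $s$ is a transposition. Let $\mathcal G_1$ be the subgroup of $\mathcal G$ acting trivially on $V$, and let $r\leq\infty$ be the minimum of $\ord_2z$ on $\mathcal G_1$. The Cayley--Hamilton theorem gives
\begin{equation}\label{CH}
z(s^2)=\tr(s)z(s).
\end{equation}
In particular every transposition has $\ord_2\tr s\geq r$.

Suppose that $r<\infty$. Let $h$ be the commutator of $\omega$ with an element attaining the minimum. Then $\det h=1$, $h\equiv1\bmod2^r$, and $\ord_2z(h)=r$. Elements of $\mathcal G_1$ with determinant $1$ have trace $2$ mod $4$. So for $i\geq r$, the power $h^{2^{i-r}}$ is $1$ mod $2^i$ and has $\ord_2z=i$, by \eqref{CH}. Its conjugates under $\omega$ give all nonzero values of $z/2^i$ mod $2$. Successive approximation with these elements has two consequences.
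\begin{enumerate}
\item[(i)] A transposition $s$ can be multiplied by an element of $\mathcal G_1$ of determinant $1$ so that its trace becomes any given element of $2^r\Z_2$. Indeed, multiplying by $1+2^iX$ changes the trace by $2^i\tr_{\mathcal O/\Z_2}(z(s)\overline{z(X)})$ modulo $2^{i+1}$.
\item[(ii)] An element of $\mathcal G_1$ with $\ord_2z>r$ is the product of an element of $\mathcal G_1\cap\mathcal O$ and a limit of products of squares in $\mathcal G_1$.
\end{enumerate}

Now $H^1(\mathcal G,V)=\Hom_{S_3}(\mathcal G_1,V)$, and such a homomorphism kills $\mathcal G_1\cap\mathcal O$ because $V^\omega=0$. So this group vanishes if $r=\infty$. If $r<\infty$, then by (ii) its elements factor through $z/2^r:\mathcal G_1\to\F_4$. There is thus at most one nonzero class $\delta_0$, and on $\mathcal G_1$ it is nonzero exactly where $\ord_2z=r$.

Suppose that $r<\infty$ and some transposition has $\ord_2(1+\det s)=r$. By (i) there is then a good $s$ with $\ord_2\tr s=r$. If $\delta_0$ exists, \eqref{CH} gives $(1+s)\delta_0(s)=\delta_0(s^2)\neq0$, so $\delta_0(s)\notin(s-1)V$.

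If $\Delta\notin\pm2\sq$, then $\Q(\sqrt\Delta)$ is not contained in $\Q(\mu_{2^\infty})$, and transpositions have arbitrary determinant. If $\Delta>0$, complex conjugation $c$ lies in $\mathcal G_1$ and $(1-c)/2$ is an idempotent of rank one, so $r=1$. If $\Delta\in2\sq$, there is a transposition of determinant $5$. So the preceding paragraph applies whenever $r<\infty$ and $\varepsilon=0$, and in particular whenever $\Delta>0$. If $\Delta<0$, then $c$ itself is good. We take $S'=S$ if $\varepsilon=0$, and take $S'$ not containing $\delta_0$ if $\varepsilon=1$.
\end{proof}

Choose the $q_i$ as in the lemma with $n=g+k$, and form $C^\sigma$, $A$ and $\p$. Let $\delta_1,\dots,\delta_g$ be the basis of $S'$ dual to the $q_i$. Let $\partial:\p/\p^2\to\Z/2^{k+1}$ be any homomorphism with $\partial\kappa$ even.

The local pairings of $\delta_i$ with $c_\partial$ sum to zero. They vanish away from the $q_j$ by Theorem~\ref{localthm}. By \eqref{nu}, the value of $c_\partial$ on a generator of tame inertia at $q_j$ is $\partial\nu_j$ times the nonzero vector of $V$ fixed by $\Frob_{q_j}$. Since $\delta_i$ is unramified at $q_j$, the local pairing there is $\partial\nu_j$ mod $2$ if $j=i$, and $0$ otherwise. Hence $\partial\nu_i$ is even.

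A homomorphism $\p/\p^2\to\F_2$ lifts to $\Z/2^{k+1}$ exactly when it kills the $2^k$-torsion. By duality we may therefore write
\begin{equation}\label{nudiv}
\nu_i=2y_i+z_i+b_i\kappa\quad\text{in }\p/\p^2,\qquad2^kz_i=0,\quad b_i\in\{0,1\}.
\end{equation}

Apply Proposition~\ref{koszul} to $C^\sigma$ with $Z=T/2^nT$ and $v=(\phi^*e_1,0,\dots,0)$. For the linear map, take $2^{-\gamma}\xi$ on the term $M^\sigma[1,\dots,1]$ and zero on the other terms of degree $g$. This is integral by Theorem~\ref{sigma}, and it kills boundaries by \eqref{xieta}. If $\tilde v\in M^\sigma$ lifts $v$, then $w\mapsto w\otimes\tilde v$ is a chain map $K(\nu_1,\dots,\nu_g)\to C^\sigma$. Therefore
\begin{equation}\label{value}
\theta(\nu_1,\dots,\nu_g)=2^{-\gamma}\xi(\tilde v)=2^{-\gamma}m\,e_1.
\end{equation}

We claim that $\theta(\kappa,x_2,\dots,x_g)\in2Z$ for all $x_i\in\p$. We may assume we are in the unramified case. Let $E_{ij}\in M_2(A)$ be the matrix units, and let $C'$ be the sum of two copies of $(C^\et)^\sigma$. Define
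\[\alpha(y)=(E_{11}y,\,E_{12}y),\qquad\beta(y_1,y_2)=\sum_{i=1}^2E_{i2}(\rho(\tau_0)+1)y_i.\]
The map $\beta$ is well defined because $\rho(\tau_0)+1$ kills $M^\mu$. Both are chain maps, and $\beta\alpha$ is multiplication by $\rho_{21}(\tau_0)=\kappa$. We have $\alpha(v)=0$ because $\phi^*e_1\in H^\mu$. The bottom row of $\rho_T(\tau_0)+1$ is $(0,2)$, and $M^\sigma\to(M^\et)^\sigma$ is onto, so $2^{-\gamma}\xi\beta$ is divisible by $2$. The claim now follows from the second part of Proposition~\ref{koszul}.

Expand the left side of \eqref{value} using \eqref{nudiv}. A term containing some $z_i$ is killed by $2^k$, so it lies in $2^{n-k}Z=2^gZ$. A term containing $\kappa$ twice is zero. Every other term lies in $2^gZ$, using the claim when $\kappa$ appears once. Since $n>g$, we conclude that $2^g$ divides $2^{-\gamma}m$.
\end{proof}

\subsection{The bound for $E$}
\begin{proof}[Proof of Theorem~\ref{main}]
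Put $t_p=1+h_p$ if $p$ has type (T), and $t_p=0$ otherwise. Put $u_p=\gamma_p+t_p-d_p$, where $\gamma_p=0$ if $p\nmid N$. Proposition~\ref{twistprop} and Theorems~\ref{localthm} and~\ref{bound} give
\[\ord_2m_E\geq\dim\Sel_2(E/\Q)+\sum_{p<\infty}u_p-d_\infty-\varepsilon.\]
Comparing \eqref{gains} with Theorem~\ref{localthm} shows that every $u_p$ is nonnegative. For $p=p_0$ we use that $\ord_p\Delta$ is odd, which gives $d_p=0$ at a multiplicative prime and $h_2\leq1$ when $p_0=2$. Moreover $u_p\geq1$ in the following cases:
\begin{itemize}
\item $p$ has type (T) or (A4);
\item $p\neq p_0$ has type (A3);
\item $p\neq p_0$ has type (M) and $\ord_p\Delta$ is odd.
\end{itemize}

If $\Delta<0$ and $\varepsilon=0$, then $d_\infty+\varepsilon=0$ and we are done. Otherwise $d_\infty+\varepsilon=1$, and we need one prime with $u_p\geq1$. If $\Delta\in\pm2\sq$, Lemma~\ref{cubic} provides an odd prime of type (A3), and it differs from $p_0$, which can only be $2$. In the remaining case $\Delta>0$, there is no $p_0$, and some odd prime has $\ord_p\Delta$ odd. That prime is on the list above, whatever its type.
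\end{proof}

\section{The effect of twisting}\label{twist}
It remains to prove Proposition~\ref{twistprop}. Comparisons of this kind appear in \cite{Wat,Del,EP}, where they involve Manin constants. Since those constants are not known to be odd when $4\mid N$, we compare the period lattices directly.

\begin{proof}[Proof of Proposition~\ref{twistprop}]
It suffices to twist at one prime. Let $E'$ be optimal with $E'[2]\cong V$, and let $f'$ be its newform, of level $N'$. Let $p$ be odd with $p^2\nmid N'$, and let $N_0$ be the prime-to-$p$ part of $N'$. Let $\psi$ be the quadratic character mod $p$, with Gauss sum $G$. The twist $f=f'\otimes\psi$ is a newform of level $N_0p^2$; call its optimal curve $E''$. We must show that $\ord_2m_{E''}\geq\ord_2m_{E'}+1+h_p$.

Let $\Lambda$ and $\Lambda'$ be the period lattices of $f$ and $f'$. Then $m_{E''}=4\pi^2\|f\|^2/\operatorname{covol}(\Lambda)$, and similarly for $E'$. Rankin's formula gives (see \cite{Del})
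\[\frac{\|f\|^2}{\|f'\|^2}=\begin{cases}(p-1)\bigl((p+1)^2-a_p(f')^2\bigr)/p&\text{if }p\nmid N',\\(p^2-1)/p&\text{if }p\mid N'.\end{cases}\]
In the first case $a_p(f')$ is even when $h_p>0$. So in both cases the ratio has valuation at least $1+h_p$. The twist of $E'$ has an isogeny of odd degree to $E''$, so
\[\Lambda_{(2)}=2^rG^{-1}\Lambda'_{(2)}\]
for some $r\in\Z$, where the subscript denotes localization at $2$. It is enough to show that $r\leq0$.

Let $\Phi$ and $\Phi'$ be the modular symbols of $f$ and $f'$, viewed as functions on degree zero divisors of $\mathbb P^1(\Q)$. The cusps map to torsion points defined over abelian fields, and over such fields our curves have no $2$-torsion. So $\Phi$ and $\Phi'$ take values in $\Lambda_{(2)}$ and $\Lambda'_{(2)}$. We have
\[f'(z)-\frac1p\sum_{a\bmod p}f'(z+a/p)=\frac1G\sum_{a\bmod p}\psi(a)f(z+a/p).\]
Suppose that $r\geq1$. Since $G^2=\pm p$, the symbol of the right side takes values in $2\Lambda'_{(2)}$. Hence $\overline\Phi=\Phi'\bmod2\Lambda'_{(2)}$ is invariant under $z\mapsto z+1/p$.

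Let $\Gamma_1=\Gamma_0(N_0)$, and let $\Gamma_2$ be its conjugate by $\smat{p&0\\0&1}^{-1}$, which contains this translation. Their intersection $\Gamma_0(N_0p)$ is a maximal subgroup of each, so $\overline\Phi$ is invariant under $\Gamma_2$. It is also invariant under $\Gamma_1$. This is clear if $p\nmid N'$. If $p\mid N'$, the Atkin--Lehner involution at $p$ fixes $\overline\Phi$ and exchanges the two groups.

The groups $\Gamma_1$ and $\Gamma_2$ generate the $\Gamma_0(N_0)$ subgroup of $\SL_2(\Z[1/p])$, as one sees from its action on the tree. So $s\mapsto\overline\Phi(s\infty-\infty)$ is a homomorphism on this subgroup. Every subgroup of finite index in $\SL_2(\Z[1/p])$ is a congruence subgroup \cite{Ser}. Therefore the periods of $f'$ on some $\Gamma(L)\subseteq\Gamma_0(N')$ lie in $2\Lambda'$.

The map $X(L)\to E'$ thus lifts through multiplication by $2$. The lift sending $\infty$ to $0$ is unique, so it is defined over $\Q(\mu_L)$, as are the cusps of $X(L)$. It sends the cusp $s\infty$, for $s\in\Gamma_0(N')$, to half the period of $s$. These points exhaust $E'[2]$. Hence $\Q(V)\subseteq\Q(\mu_L)$, which is impossible because $\Q(V)$ has Galois group $S_3$.
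\end{proof}

\end{document}
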